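# Finite-time blow-up from smooth data for the thermal quasi-geostrophic and the two-dimensional inhomogeneous Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crisan, Holm, Luesink, Mensah and Pan proved local well-posedness of the thermal quasi-geostrophic (TQG) equations and asked whether strong solutions exist globally. We show that in general they do not. For every smooth bathymetry and Coriolis parameter there are $C^\infty$ periodic data whose solution blows up in finite time, with no forcing. Such data are dense in $W^{1,p}$ for every $p<\infty$. The singularity forms at one point, and the solution stays bounded in every Hölder space below Lipschitz. The same theorem holds for the two-dimensional inhomogeneous incompressible Euler equations and for the Boussinesq equations.

## 1. Results

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ let $D_t=\partial_t+u\cdot\nabla$. We study $D_tb=0$, $\operatorname{div}u=0$, coupled with one of
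$$D_t(\Delta\psi-\psi+f)=(u-\tfrac12\nabla^\perp h)\cdot\nabla b,\qquad u=\nabla^\perp\psi,\tag{TQG}$$
$$b\,D_tu+\nabla\pi=0,\qquad b>0,\tag{IE}$$
$$D_t\Delta\psi=\partial_1b,\qquad u=\nabla^\perp\psi.\tag{Bq}$$
Here $f,h\in C^\infty(\mathbb T^2)$ are arbitrary, possibly zero. The mean of $\psi$ plays no role and is taken to be zero. A *datum* is a smooth pair $(b,u)$ with $\operatorname{div}u=0$, with $b>0$ for (IE) and $\int u=0$ otherwise. Each datum has a unique local smooth solution (see [1] for (TQG); the other two cases are classical).

**Theorem 1.** Consider any of the three systems. Let $(b^\circ,u^\circ)$ be a datum, and let $x^\circ\in\mathbb T^2$, $p<\infty$, $\delta>0$. There are $T_*\in(0,\delta)$, a point $x_*$ within $\delta$ of $x^\circ$, and a solution $(b,u)\in C^\infty([0,T_*)\times\mathbb T^2)$ with the following properties.

**(a)** $\|(b,u)(0)-(b^\circ,u^\circ)\|_{W^{1,p}}<\delta$.

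**(b)** Along a particle path $x(t)\to x_*$ and a sequence of times $t\uparrow T_*$,
$$|\nabla b(t,x(t))|=(T_*-t)^{-4+o(1)},\qquad |\operatorname{curl}u(t,x(t))|=(T_*-t)^{-2+o(1)}.$$

**(c)** For every $\epsilon\in(0,1)$, $\sup_{t<T_*}\|(b,u)(t)\|_{C^{1-\epsilon}}<\infty$. The solution extends smoothly to $([0,T_*]\times\mathbb T^2)\setminus\{(T_*,x_*)\}$.

So the maximal TQG solution of [1] can have a finite lifespan, whatever $f$ and $h$ are. If $f=h=0$, the scaling $(b,u)\mapsto\epsilon(b,u)(\epsilon t)$ gives blow-up from data arbitrarily small in $C^\infty$. For (IE) one may take $b^\circ\equiv1$. Hence the global regularity of two-dimensional Euler flow fails for densities uniformly as close to constant as we like.

### Previous results

*TQG.* The known theory is local: well-posedness [1] and a Beale–Kato–Majda criterion [2]. To my knowledge no singular solution was known.

*Inhomogeneous Euler.* Córdoba, Laín-Sanclemente and Martínez-Zoroa [3] obtained blow-up with an external force of class $C^{1,\alpha}$, $\alpha<\sqrt{4/3}-1$. I know of no unforced result.

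*Boussinesq.* Blow-up was proved with a boundary by Chen and Hou [4], for $C^{1,\alpha}$ data by Elgindi and Pasqualotto [5], and with a smooth force by Alpöge and Buckmaster [6]. Following the unforced three-dimensional Euler construction [9] (see also [10]), Chen, Hou and Xiang [7] obtained unforced blow-up from smooth data on $\mathbb T^2$. Shao, Wei and Zhang [8, Theorem 1.4] obtained it on $\mathbb R^2$, with prescribed initial velocity and a temperature small in $L^\infty$.

Thus the existence of a singularity is new for (TQG) and (IE). For (Bq) it is known, and Theorem 1 adds density near every datum and the description (b), (c). I do not prove stability of the blow-up, and I do not treat the regularised $\alpha$-TQG model of [1].

### Method and credit

We add localised waves of increasing frequency, each amplified by its predecessor. This strategy is due to Córdoba and Martínez-Zoroa [11]. From [9] we take the correction of errors by a two-point problem in time. That problem is coercive under a one-sided bound on the pressure Hessian, and a one-sided wave profile preserves the bound. Smoothing between steps also appears in [10], and a similar Lagrangian setting in [8].

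In [6], a force brings both the vorticity of a wave and its rate of change to zero before the next wave grows. The unforced mechanism of [7], as described in [8], uses the first return of that vorticity to zero.

The new ingredient here is a *nearly double zero that reproduces itself without a force*. Suppose the vorticity of a wave has two zeros a distance $2\tau$ apart, and its gradient has size $\tau^{-4}$. Then the next wave obeys a universal equation in rescaled time,
$$w''=\frac{\mu^2}{\xi^4(3-\xi)^2}\,w .$$
The singularity at $\xi=0$ provides the amplification. For a suitable $\mu$ the new wave again has a double zero, so the next $\tau$ can be chosen far smaller. This separation of scales lets crude polynomial estimates suffice, and no symmetry is needed.

## 2. Lagrangian formulation

Let $J$ be rotation by $\pi/2$, so $\nabla^\perp=J\nabla$. Put $\{g,g'\}=J\nabla g\cdot\nabla g'$ and $[U,X]=\sum_i\{U_i,X_i\}$.

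A *motion* is a smooth map $X(t,a)$, $0\le t\le T$, with $X-a$ periodic. We do not require $X(0,a)=a$. Write $F=\nabla_aX$. If $\det F=1$, then $X(t)$ is a diffeomorphism of $\mathbb T^2$ and $[U\circ X,X]=(\operatorname{curl}U)\circ X$.

Fix a smooth function $b_*(a)$, positive for (IE), and define:

| | $W$ | $m$ | $\nu$ | $\beta$ | $\gamma$ |
|---|---|---|---|---|---|
| (TQG) | $\ddot X+\beta J\dot X-\frac12b_*\nabla h(X)$ | $1$ | $1$ | $f(X)-b_*$ | $J\dot X+\frac12\nabla h(X)$ |
| (IE) | $b_*\ddot X$ | $b_*$ | $0$ | $0$ | $-\ddot X/b_*$ |
| (Bq) | $\ddot X-b_*e_2$ | $1$ | $0$ | $0$ | $e_2$ |

With $\Psi=-\Delta^{-1}\operatorname{div}(F^TJ\dot X)$, set
$$\mathcal E(X)=(\mathcal E_1,\mathcal E_2,\mathcal E_3)=\Big(\det F-1,\ \ [W,X]-\nu\dot\Psi,\ \ \int m\,(X-a)\,da\Big).$$
The first two components always have mean zero. We call $X$ a *solution* if $\mathcal E(X)=0$. In that case $b=b_*\circ X^{-1}$ and $u=\dot X\circ X^{-1}$ solve the Eulerian system, as we now check.

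If $m=1$, then $u$ has mean zero, so $u=\nabla^\perp\psi$ and $\Psi=\psi\circ X$. The identities $\operatorname{curl}(gJu)=u\cdot\nabla g$ and $\operatorname{curl}(b\nabla h)=-\nabla^\perp h\cdot\nabla b$ turn $\mathcal E_2=0$ into (TQG). The case (Bq) is immediate. For (IE), $bD_tu$ has zero curl and zero mean, so it is a periodic gradient. Conversely, the flow of an Eulerian solution with $b(0)=b_*$ and $\int mu(0)=0$ is a solution in this sense.

The linearisation of $W$ is $W'\eta=m(\ddot\eta+\beta J\dot\eta+B\eta)$, with a matrix $B$ that vanishes except for (TQG). When $F$ is invertible, define the matrix $A$ by
$$\ddot F+\beta J\dot F+AF=\gamma\otimes\nabla b_*,\qquad\text{equivalently}\qquad\nabla_aW=m(B-A)F.\tag{2.1}$$
It plays the role of the pressure Hessian. Let $\mathcal K(X)$ be the least number such that $|\dot X|\le\mathcal K$ and $v\cdot Av\le\mathcal K|v|^2$ everywhere, for all vectors $v$. Fix
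$$K\ge2+\|f\|_\infty+\|b_*\|_\infty,\qquad T_0=\frac{\min m}{8K\max m}.$$

Constants may depend on $b_*,f,h,K$. The norms $C^j$ include time derivatives. For $\Lambda\ge2$, a function is *$\Lambda$-tame* if its $C^j$ norm is at most $\Lambda^{C_j}$ for every $j$. For a motion this refers to $X-a$. In each statement, the exponents in the conclusion depend only on those in the hypotheses and on $b_*,f,h,K$.

## 3. Correcting approximate solutions

Let $H^2_0$ denote the mean-zero functions in $H^2(\mathbb T^2)$, and put
$$\mathcal X=C^2_tH^3,\qquad \mathcal Y=C^2_tH_0^2\times C_tH_0^2\times C^2_t(\mathbb R^2)\times H^2_0\times H_0^2 .$$

**Lemma 2.** Let $X$ be a $\Lambda$-tame motion with $\Lambda^{-1}\le T\le T_0$, $\mathcal E_1(X)=\mathcal E_3(X)=0$ and $\mathcal K(X)\le K$. Then
$$\eta\mapsto\big(\mathcal E'(X)\eta,\ [\eta,X]_{t=0},\ [\eta,X]_{t=T}\big)$$
is an isomorphism $\mathcal X\to\mathcal Y$. Its inverse has norm at most $\Lambda^C$ and takes tame data to tame functions.

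*Proof.* Let $\Pi$ subtract the $m$-weighted mean. By the Helmholtz decomposition in the variable $x=X(t,a)$, we can write uniquely
$$\eta=c(t)+\Pi\big(F^{-T}\nabla g+\{\zeta,X\}\big),$$
where $g,\zeta$ have mean zero, $\Delta_xg=\mathcal E_1'\eta$ and $\Delta_x\zeta=[\eta,X]$. In the variable $a$, the operator $\Delta_x$ has tame coefficients and ellipticity at least $\Lambda^{-C}$. So the data determine $c,g,\zeta(0),\zeta(T)$ with bounds polynomial in $\Lambda$. After subtracting their contributions, we must solve
$$\mathsf S\zeta:=\mathcal E_2'(X)\,\Pi\{\zeta,X\}=\mathsf r,\qquad\zeta(0)=\zeta(T)=0 .$$

Put $\eta_0=\{\zeta,X\}=FJ\nabla\zeta$, which has mean zero, and $\eta=\Pi\eta_0$. Either $m=1$ and $\eta=\eta_0$, or $\beta=B=\nu=0$. Integration by parts and (2.1) give
$$\int\zeta[W'\eta,X]=-\int\eta_0\cdot W'\eta,\qquad \int\zeta[W,\eta]=\int m\,\eta_0\cdot(B-A)\eta_0 .$$
If $\nu=1$, then $\nabla\Psi=-F^TJ\dot X$. Linearising the right side and using $F^TJF=J$ gives
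$$\Psi'\eta=\dot\zeta+\{\zeta,\Psi\}=\dot\zeta-\eta_0\cdot J\dot X.$$
Therefore
$$\iint\zeta\,\mathsf S\zeta=\iint m\big(|\dot\eta|^2-\beta\,\eta_0\cdot J\dot\eta_0-\eta_0\cdot A\eta_0\big)+\nu\iint\dot\zeta\,(\dot\zeta-\eta_0\cdot J\dot X).$$
In $L^2_{t,a}$ we have $\|\eta_0\|\le T\|\dot\eta_0\|$ and $\|\dot\eta_0\|\le\|\dot\eta\|$. By the choice of $T_0$,
$$\iint\zeta\,\mathsf S\zeta\ge\tfrac12(\min m)\|\dot\eta_0\|^2\ge\Lambda^{-C}\|\zeta\|_{H^1_tH^1}^2 .$$

We have $\mathsf S\zeta=\mathsf S_2\ddot\zeta+\mathsf S_1\dot\zeta+\mathsf S_0\zeta$. Each $\mathsf S_i$ is a spatial differential operator of order at most two with tame coefficients, plus a finite-rank term with tame kernel. Lax–Milgram gives a unique solution.

The commutator of $\mathsf S$ with $\partial_a$ has the same form. Difference quotients and induction therefore give
$$\|\zeta\|_{H^1_tH^{j+2}}\le\Lambda^{C_j}\|\mathsf r\|_{L^2_tH^j}.$$
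Finally, $\mathsf S_2$ is elliptic and $-\int\zeta\,\mathsf S_2\zeta=\int(m|\eta|^2+\nu\zeta^2)$, so its inverse has polynomial bounds. The equation $\ddot\zeta=\mathsf S_2^{-1}(\mathsf r-\mathsf S_1\dot\zeta-\mathsf S_0\zeta)$ then gives the time regularity. ∎

The next lemma prevents the loss of derivatives from accumulating. It is important that the sequence $(c_j)$ does not depend on $r$.

**Lemma 3.** There is a sequence $(c_j)$ with the following property. For each $r$ there is $M$ such that, for all large $k$, the following holds. Let $Y$ be a motion with $k^{-1}\le T\le T_0$ and
$$\|Y-a\|_{C^j}\le k^{j+1}\ \ (j\le2M),\qquad\|\mathcal E(Y)\|_{C^0}\le k^{-M},\qquad\mathcal K(Y)\le K-k^{-1}.$$
Then there is a solution $X$ on $[0,T]$ with
$$\|X-Y\|_{C^r}\le k^{-r},\qquad\|X-a\|_{C^j}\le k^{c_j}\quad\text{for all }j.$$

*Proof.* Here *tame* means $k$-tame with exponents independent of $r$ and $M$. Call a number *negligible* if it is below any prescribed power of $1/k$ once $M$, and then $k$, are large. By interpolation, a tame function with negligible supremum is negligible in each fixed $C^j$.

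*Smoothing.* Extend $Y-a$ past $t=0,T$ by its Taylor polynomials in $t$ of degree $M$, cut off at distance $1/k$. Convolve at scale $k^{-2}$ with a fixed Schwartz kernel of integral one whose higher moments all vanish. The resulting motion $Y'$ satisfies
$$\|Y'-a\|_{C^j}\le C_jk^{2j+2}\ \ (\text{all }j),\qquad\|Y'-Y\|_{C^j}\le C_Mk^{2j+1-M}\ \ (j\le M).$$
Thus $Y'$ is tame and $\mathcal E(Y')$ is negligible.

*Restoring the constraints.* We use Moser's trick. Write $\det\nabla Y'=1+g$. For each $t$, let $\Phi$ be the flow from $s=0$ to $s=1$ of the field $-\nabla\Delta^{-1}g/(1+sg)$. This field is tame and negligible in $C^1$, so $\Phi-a$ is tame and negligible. The continuity equation gives $\det\nabla(Y'\circ\Phi)=1$. Subtract a function of $t$ from $Y'\circ\Phi$ to make $\mathcal E_3$ vanish, and call the result $\bar X$. It satisfies the hypotheses of Lemma 2 with $\Lambda=k$, and both $\bar X-Y$ and $\mathcal E(\bar X)$ are negligible.

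*Solving the equation.* Since $H^2$ and $H^3$ are algebras, the map
$$\mathcal G(\eta)=\big(\mathcal E(\bar X+\eta),\ [\eta,\bar X]_{t=0},\ [\eta,\bar X]_{t=T}\big)$$
is smooth from $\mathcal X$ to $\mathcal Y$. On the unit ball its $j$th derivative is bounded by $k^{C_j}$. Also $\|\mathcal G'(0)^{-1}\|\le k^C$, and $\mathcal G(0)$ is negligible. The contraction principle gives a zero $\eta$, negligible in $\mathcal X$, with $\|\mathcal G'(\eta)^{-1}\|\le2k^C$.

*Regularity.* Define $\mathcal G_z$ by translating $b_*$ and $\bar X$ by $z\in\mathbb R^2$. It is smooth in $(z,\eta)$, with the same kind of bounds, and $\mathcal G_z(\eta(\cdot,\cdot+z))=0$. By the implicit function theorem, $z\mapsto\eta(\cdot,\cdot+z)\in\mathcal X$ is smooth near $0$. Implicit differentiation bounds its $j$th derivative by $k^{C_j}$.

So $X=\bar X+\eta$ is polynomially bounded in every $C^2_tH^j$, and $(b,u)$ in every $C_tH^j$. The Eulerian equations and $\dot X=u(t,X)$ then bound all time derivatives. For (IE) this uses elliptic estimates for $\operatorname{div}(b^{-1}\nabla\pi)=-\operatorname{div}(u\cdot\nabla u)$. Hence $X$ is tame, which defines $(c_j)$, and $\eta$ is negligible in $C^r$. ∎

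## 4. Wave packets

Let $X$ be a solution and $\mathbf e$ a unit vector. Put
$$\ell=F\mathbf e,\qquad\mathbf t=\ell/|\ell|=(\cos\phi,\sin\phi),\qquad\mathbf n=J\mathbf t,\qquad\mathcal D=\partial_t^2+\beta J\partial_t+A .$$
For a scalar $y$, direct computation gives
$$\mathcal D(y\mathbf t)=(\ddot y-Vy)\,\mathbf t+|\ell|^{-1}P\,\mathbf n,\tag{4.1}$$
where
$$V=\dot\phi^2+\beta\dot\phi-\mathbf t\cdot A\mathbf t,\qquad P=|\ell|\big((2\dot\phi+\beta)\dot y+(\ddot\phi+\mathbf n\cdot A\mathbf t)y\big).\tag{4.2}$$
A *wave* is a positive solution of $\ddot y=Vy$. We write $\alpha=y/|\ell|$. By (2.1), $\mathcal D\ell=(\partial_{\mathbf e}b_*)\gamma$. So the wave equation and $P$ can also be written as
$$\frac{d}{dt}(|\ell|^2\dot\alpha)=-(\partial_{\mathbf e}b_*)(\gamma\cdot\ell)\,\alpha,\qquad P=(\partial_{\mathbf e}b_*)(\gamma\cdot J\ell)\,\alpha+(2\dot\phi+\beta)|\ell|^2\dot\alpha .\tag{4.3}$$

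**Lemma 4.** Let $X$ be a $\Lambda$-tame solution with $\Lambda^{-1}\le T\le T_0$ and $\mathcal K(X)\le K$. Let $\mathcal U$ be a disc about $0$ of radius at most $1/4$. Let $y$ be a wave on $[0,T]\times\mathcal U$ such that $\log y$ is tame, $y\le2$, and $y(t',a)\le2y(t,a)$ for $t'\le t$. Let $z(a,\theta)$ be tame, compactly supported in $a\in\mathcal U$, and $1$-periodic with mean zero in $\theta$.

Then there are tame $\bar Z_j(t,a)$ and $\tilde Z_j(t,a,\theta)$, with $\tilde Z_j$ supported in $\mathcal U$ and $\tilde Z_1=z\mathbf t$, such that for all $N,k\ge1$ the motion
$$Y=X+\sum_{j=1}^Nk^{-j}\,(\bar Z_j+y\tilde Z_j)(t,a,k\,J\mathbf e\cdot a)$$
satisfies $\|\mathcal E(Y)\|_{C^0}\le\Lambda^{C_N}k^{-N}$.

*Proof.* A *profile* is a function $\bar g(t,a)+y\tilde g(t,a,\theta)$, where $\bar g,\tilde g$ are tame and $\tilde g$ has zero $\theta$-mean and is supported in the $a$-support of $z$. Since $y\le2$ and $\log y$ is tame, profiles are closed under products and derivatives. Write $Z_j=\bar Z_j+y\tilde Z_j$.

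*The expansion.* Under the substitution $\theta=kJ\mathbf e\cdot a$, the bracket becomes
$$\{g,g'\}+k\,(\partial_{\mathbf e}g\,\partial_\theta g'-\partial_\theta g\,\partial_{\mathbf e}g').$$
There is no $k^2$ term. We expand $f(Y)$ and $\nabla h(Y)$ by Taylor's formula. The integral of an oscillating part $y\tilde g$ is $O(\Lambda^{C_i}k^{-i})$ for every $i$, by integration by parts.

The operator $\Delta^{-1}\operatorname{div}$ in $\Psi$ acts on mean parts as it stands. On oscillating parts, we invert $k^2\partial_\theta^2+2k\partial_\theta\partial_{J\mathbf e}+\Delta$ by its Neumann series in $1/k$, which is local in $a$. By elliptic estimates, truncations of this series approximate the true inverse to any order. Thus $\Delta^{-1}\operatorname{div}$ maps an oscillating part to a series of oscillating parts and gains a factor $1/k$.

It follows that $(\mathcal E_1,\mathcal E_2)(Y)$ has an expansion $\sum_{j\ge0}k^{-j}E_j$ in profiles, with remainders polynomial in $\Lambda$, and
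$$E_j=\mathcal M\,\partial_\theta Z_{j+1}+\mathcal N_j(Z_1,\dots,Z_j),\qquad\mathcal N_0=0,$$
$$\mathcal Mv=\big(J\ell\cdot v,\ \ \partial_{\mathbf e}W\cdot v-\ell\cdot W'v\big).$$
By (2.1) and (4.1), $\mathcal M(w\mathbf t)=(0,-m|\ell|(\ddot w-Vw))$. So $\tilde Z_1=z\mathbf t$ gives $E_0=0$. Suppose now that $Z_1,\dots,Z_{j-1},\tilde Z_j$ have been chosen.

*The mean part.* The $\theta$-mean of $\mathcal N_j$ is $(\mathcal E_1',\mathcal E_2')(X)\bar Z_j$ plus known terms. Indeed, every other occurrence of $\bar Z_j$ is a $\theta$-independent factor times a $\theta$-derivative. The known terms have zero spatial integral, because $\mathcal E_1(Y)$ and $\mathcal E_2(Y)$ do for all $k$. Lemma 2 gives a tame $\bar Z_j$, with $\int m\bar Z_j=0$, for which $\mathcal N_j$ has zero $\theta$-mean.

*The oscillating part.* We solve $\mathcal M(y\tilde Z_{j+1})=-\partial_\theta^{-1}\mathcal N_j$. The first component determines $\mathbf n\cdot\tilde Z_{j+1}$. The second then reads $\ddot w-Vw=yg$ for $w=y\,\mathbf t\cdot\tilde Z_{j+1}$, with $g$ tame. A solution is
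$$\frac wy(t)=\int_0^t\!\!\int_0^{t'}\frac{y(t'')^2}{y(t')^2}\,g(t'')\,dt''\,dt',$$
and this is tame by the hypotheses on $y$. Hence $E_j=0$.

Only oscillating parts contribute to $\mathcal E_3(Y)$, so it obeys the stated bound too. ∎

## 5. The model equation

Let $\sigma(\xi)=\xi^2(3-\xi)$ on $(0,2]$. We will use the following bound, which comes from comparison with $D+1/(\xi'-\xi/2)$:
$$Q'+Q^2\le D^2\ \text{ on }[\xi/2,\xi]\quad\Longrightarrow\quad Q(\xi)\le D+2/\xi .\tag{5.1}$$

**Lemma 5.** For each $\mu>0$, the equation $Q'+Q^2=\mu^2/\sigma^2$ has exactly one nonnegative solution $Q_\mu$ on $(0,2]$. Moreover:

1. $Q_\mu(\xi)$ is strictly increasing in $\mu$.
2. If $Q_i\ge0$ and $Q_i'+Q_i^2\to\mu^2/\sigma^2$ in $C^1_{\rm loc}(0,2]$, then $Q_i\to Q_\mu$ in $C^2_{\rm loc}(0,2]$.
3. Put $q_\mu=Q_\mu-\sigma'/\sigma$. There are $\mu_*>0$ and $\xi_*\in(0,1)$ with $q_{\mu_*}(\xi_*)=q_{\mu_*}'(\xi_*)=0<q_{\mu_*}''(\xi_*)$.

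*Proof.* By (5.1), nonnegative solutions are locally uniformly bounded. The solutions vanishing at $\xi=1/i$ are nonnegative afterwards, and a subsequential limit gives existence.

Given a nonnegative solution, $w=\exp\int_2^\xi Q$ is nondecreasing and solves $w''=\mu^2w/\sigma^2$. So $w'$ is bounded near $0$ and $w/\sigma^2$ is integrable, which forces $w(0+)=0$. For two such functions, with $w_i''=v_iw_i$, the Wronskian vanishes at $0$. Hence
$$w_1w_2\,(Q_2-Q_1)=\int_0^\xi(v_2-v_1)\,w_1w_2 .$$
This gives uniqueness and part 1. Part 2 follows from uniqueness and compactness. Taking $w_2=\xi e^{-\mu/\xi}$, for which $v_2=\mu^2/\xi^4\ge\mu^2/\sigma^2$, also gives
$$Q_\mu\le1/\xi+\mu/\xi^2 .\tag{5.2}$$

For part 3, note that $\sigma\sigma''=6\xi^2(3-\xi)(1-\xi)$ is strictly log-concave on $(0,1)$. It has a maximum at some $\xi_m$ and a negative derivative on $(\xi_m,1)$. For $\xi\in[\xi_m,1)$ put $\mu(\xi)=\sqrt{\sigma\sigma''(\xi)}$, and consider the continuous function $\xi\mapsto q_{\mu(\xi)}(\xi)$.

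It is positive at $\xi_m$, because
$$\sigma w\,q_\mu=\sigma w'-\sigma'w=\int_0^\xi(\mu^2-\sigma\sigma'')\,\frac w\sigma .$$
By (5.2), its upper limit as $\xi\to1$ is at most $1-\frac32<0$. So it vanishes at some $\xi_*\in(\xi_m,1)$. Put $\mu_*=\mu(\xi_*)$. The identity
$$q'+q^2+2q\,\sigma'/\sigma=(\mu^2-\sigma\sigma'')/\sigma^2$$
gives $q'=0$ and $q''=-(\sigma\sigma'')'/\sigma^2>0$ at $\xi_*$. ∎

By Lemma 5 we can fix a compact interval $\mathcal I\subset(0,1)$ around $\xi_*$, and $0<\mu_-<\mu_*<\mu_+$, such that for all $\mu\in[\mu_-,\mu_+]$
$$q_\mu''>0\text{ on }\mathcal I,\qquad q_\mu>0\text{ on }\partial\mathcal I,\qquad \min_{\mathcal I}q_{\mu_-}<0<\min_{\mathcal I}q_{\mu_+}.\tag{5.3}$$

## 6. The induction

For large $L$ put
$$G=\exp(L^{3/4}),\qquad\rho=\exp(-L^3),\qquad k=\exp(L^4),\qquad\xi_0=L^{-11}.$$
A *stage of level $L$* consists of a solution $X$ on $[0,T]$, a unit vector $\mathbf e$, a wave $y(t)$ at the label $a=0$, and a number $\tau$ with $2\tau\le T\le T_0$. With $t_1=T-2\tau$, we require:

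- **(S1)** $\|X-a\|_{C^j}\le\exp(c_jL^2)$ for all $j$, and $\mathcal K(X)\le K-1/L$.
- **(S2)** $\|X(\cdot,0)\|_{C^4}+\|F(\cdot,0)\|_{C^4}\le G$, $\ y(T)=1$, and $-K\le\dot y/y\le G$.
- **(S3)** $G^{-1}\le\tau e^L\le G$, $\ \dot\alpha(t_1)=\dot\alpha(T)=0$, $\ \dddot\alpha(t_1)\ge G^{-1}$, and $P(t_1)\ge G^{-1}$.
- **(S4)** $P\ge-e^{-5L}$ on $[0,T]$.

The wave $y$ is the one about to be added to $X$. Put $t^\sharp=t_1+\tau\xi_0$.

**Proposition 6.** For every $r\ge5$ there is $L(r)$ with the following property. Every stage of level $L\ge L(r)$ has a successor $(X^+,T^+,\mathbf e^+,y^+,\tau^+)$, a stage of level $L^2$, such that:

**(i)** $[t_1^+,T^+]\subset t_1+\tau\mathcal I$, and $y^+\le\exp(-L^{10})$ on $[0,t^\sharp]$.

**(ii)** For $i+j\le r$,
$$|\partial_t^i\nabla_a^j(X^+-X)|\le k^{-1+1/r}\big(1+k^j\,y(t)\,\mathbf 1_{|a|\le\rho}\big).$$

**(iii)** $|F^+-F|+|\dot F^+-\dot F|\le e^{5L}$ everywhere. At $a=0$, for some $\lambda=\tau^{-4}G^{O(1)}$,
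$$F^+=F(\mathrm{Id}+\lambda\alpha\,\mathbf e\otimes J\mathbf e)+O(k^{-1/2})\quad\text{in }C^4_t .$$

*Proof.* Constants are independent of $L$ and of the stage, and the exponents of $G$ are also independent of $r$. By (S2), at $a=0$ the functions $\ell,|\ell|^{-1},y,\alpha$ are $O(G^C)$ in $C^4$, and $\beta,A,V,P$ are $O(G^C)$ in $C^2$. Note that $G^C=\tau^{o(1)}$.

**Step 1: adding the wave with any amplitude $0<\lambda\le e^{9L/2}$.**

Let $\Lambda=1/\rho$ and $\mathcal U=\{|a|<\rho\}$. By (S1), the coefficients in (4.2) differ on $\mathcal U$ from their values at $a=0$ by at most $\rho\exp(CL^2)\le\rho^{1/2}$.

For $a\in\mathcal U$, solve $\dot R+R^2=V$ with $R(0,a)=\dot y(0)/y(0)$. The difference $d=R(t,a)-R(t,0)$ satisfies
$$\dot d=V(t,a)-V(t,0)-(2R(t,0)+d)\,d .$$
Since $R(t,0)\ge-K$, we get $|d|\le\rho^{1/2}$. Each $a$-derivative of $R$ solves a linear equation with coefficient $-2R\le2K+2$, so $R$ is $\Lambda$-tame. Thus $y(t,a)=\exp(-\int_t^TR)$ extends $y$ to a wave satisfying the hypotheses of Lemma 4. On $\mathcal U$,
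$$y(t,a)\le2y(t,0),\qquad-2e^{-5L}\le P(t,a)\le G^C.\tag{6.1}$$

Choose a tame cutoff $0\le\chi\le1$, supported in $\mathcal U$, with $\chi(0)=1$. Choose a tame periodic function $\Theta$ of mean zero with
$$\Theta'(0)=1,\qquad-e^{-6L}\le\Theta'\le1 .$$
For instance, let $\Theta'$ be a narrow bump minus its mean, suitably normalised.

Apply Lemma 4 with $z=\lambda\chi\Theta$ and $N=M+1$, where $M$ is given by Lemma 3. Since $\Lambda^C=k^{C/L}$, for large $L$ the motion $Y$ satisfies the first two displayed hypotheses of Lemma 3. It also satisfies (ii) with room to spare.

Put $w=\lambda\chi\,\Theta'(kJ\mathbf e\cdot a)$, which does not depend on $t$. Uniformly in $a$, and up to errors $O(\Lambda^C/k)$ in $C^4_t$,
$$Y=X,\qquad\nabla Y=F+w\,y\mathbf t\otimes J\mathbf e=F(\mathrm{Id}+w\alpha\,\mathbf e\otimes J\mathbf e).\tag{6.2}$$
The last matrix has determinant one, and its inverse transpose maps $J\mathbf e$ to $J\ell$. So (2.1) and (4.1) give
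$$A_Y=A-wP\,\mathbf n\otimes\mathbf n+O(\Lambda^C/k)\quad\text{in }C^2_t .\tag{6.3}$$
By (6.1) and the bounds on $\Theta'$, we have $wP\ge-2e^{-L/2}$. Hence $\mathcal K(Y)\le K-1/(2L)$.

Lemma 3 now gives a solution $X^+$ on $[0,T]$. It satisfies (6.2), (6.3), (ii), and (S1) at level $L^2$. Once we choose $\lambda=\tau^{-4}G^{O(1)}$, it also satisfies (iii).

**Step 2: the next wave, with the errors omitted.**

From now on $a=0$. Let $\kappa=\dddot\alpha(t_1)$. For $\mu\in[\mu_-,\mu_+]$ set
$$\lambda=\frac{36\,P(t_1)}{\mu^2|\ell(t_1)|^4\kappa^2\tau^4},\qquad S=\tfrac16\lambda|\ell(t_1)|^2\kappa\tau^3 .$$
Then $\lambda=\tau^{-4}G^{O(1)}\le e^{9L/2}$, $\ S=\tau^{-1}G^{O(1)}$, and $\tau^2\lambda P(t_1)=\mu^2S^2$. Define
$$\hat F=F(\mathrm{Id}+\lambda\alpha\,\mathbf e\otimes J\mathbf e),\qquad\hat A=A-\lambda P\,\mathbf n\otimes\mathbf n,$$
$$v=J\mathbf e-\lambda\alpha(t_1)\mathbf e,\qquad\mathbf e^+=v/|v| .$$
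Hats will denote the quantities in (4.2) formed from $\hat F,\hat A,\beta,\mathbf e^+$.

Let $\hat R$ solve $\partial_t\hat R+\hat R^2=\hat V$ with $\hat R(0)=K$, and put $\hat y=\exp\int\hat R$. Since $\hat A\le K$ as a quadratic form, $\hat V\ge-2K^2$. So $\partial_t\hat R\ge-3K^2$ whenever $0\le\hat R\le K$. As $T\le1/(8K)$,
$$0<\hat R\le K+\sup|\hat V|^{1/2}\le e^{CL}\quad\text{on }[0,T].\tag{6.4}$$

Since $\det F=1$, we have
$$\hat Fv=\frac{\mathbf n-s\,\mathbf t}{|\ell|},\qquad s=\lambda|\ell|^2\big(\alpha(t_1)-\alpha\big)-\ell\cdot FJ\mathbf e .$$
Use the variable $\xi\in[0,2]$ defined by $t=t_1+\tau\xi$. The function $\dot\alpha$ vanishes at $\xi=0$ and $\xi=2$, as does $\sigma'$. Also $\dddot\alpha=\kappa+O(\tau G^C)$ and $\sigma'''=-6$. Therefore, in $C^3_\xi[0,2]$,
$$\alpha(t_1)-\alpha=\tfrac16\kappa\tau^3\big(\sigma+O(\tau G^C)\big),\qquad s=S\big(\sigma+O(\tau G^C)\big).\tag{6.5}$$

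On $[\xi_0/2,2]$ we have $\sigma\ge1/G$. So there $s>0$ and $1/s=O(\tau G^C)$ in $C^3_\xi$. Up to a constant, $\hat\phi=\phi-\arctan(1/s)$. Hence $\partial_t\hat\phi=O(G^C)$ in $C^2_\xi$. Moreover
$$\hat{\mathbf t}\cdot\mathbf n=(1+s^2)^{-1/2},\qquad\hat{\mathbf n}\cdot\mathbf n=-s\,(1+s^2)^{-1/2}.$$
On this interval we obtain
$$\tau^2\hat V=\frac{\tau^2\lambda P}{1+s^2}+O(\tau^2G^C)=\frac{\mu^2}{\sigma^2}+O(\tau G^C)\quad\text{in }C^1_\xi,\tag{6.6}$$
and $\partial_\xi\log|\hat\ell|=\sigma'/\sigma+O(\tau G^C)$ in $C^2_\xi$.

By (6.4) and Lemma 5(2), as $L\to\infty$,
$$\hat q:=\partial_\xi\log\hat\alpha=\tau\hat R-\partial_\xi\log|\hat\ell|\ \longrightarrow\ q_\mu\quad\text{in }C^2(\mathcal I),\tag{6.7}$$
uniformly in $\mu$ and in the stage.

By (5.1), $\tau\hat R\le G^C$ on $[\xi_0,2]$. So on that interval
$$\frac{\hat P}{|\hat\ell|\,\hat y}=\frac{\lambda Ps}{1+s^2}+O(\tau^{-1}G^C)\ge\tau^{-3}G^{-C}\ge2.\tag{6.8}$$

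**Step 3: choosing the amplitude.**

The function $\hat q$ depends continuously on $\mu$. By (5.3) and (6.7), we can choose $\mu$ so that
$$\min_{\mathcal I}\hat q=-\exp(-2L^2).$$
This fixes $\lambda$, $\mathbf e^+$ and $X^+$.

Let $R^+$ solve $\dot R^++(R^+)^2=V^+$ with $R^+(0)=K$, where $V^+$ is formed from $X^+$ and $\mathbf e^+$. It satisfies (6.4) for the same reason as $\hat R$. The difference $d=R^+-\hat R$ solves
$$\dot d=V^+-\hat V-(R^++\hat R)\,d,$$
so $|d|\le\sup|V^+-\hat V|$. The relevant norms of $\hat F$, $\hat A$ and $1/|\hat\ell|$ are at most $e^{CL}$. Thus (6.2) and (6.3) show that $\ell^+,V^+,R^+$ differ from their hatted versions by $O(k^{-1/3})$ in $C^4,C^2,C^3$ respectively. This is much smaller than $\exp(-2L^2)$.

Consequently $q^+=\tau R^+-\partial_\xi\log|\ell^+|$ satisfies $(q^+)''\asymp1$ on $\mathcal I$, is positive on $\partial\mathcal I$, and has a negative minimum of size comparable to $\exp(-2L^2)$. It therefore has two zeros $\xi_1<\xi_2$ in $\mathcal I$, with $\xi_2-\xi_1\asymp\exp(-L^2)$. Set
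$$T^+=t_1+\tau\xi_2,\qquad\tau^+=\tfrac12\tau(\xi_2-\xi_1),\qquad y^+=\exp\Big(-\int_t^{T^+}R^+\Big),$$
and restrict $X^+$ to $[0,T^+]$. Then $t_1^+=t_1+\tau\xi_1$. We check the remaining conditions, using $e^{CL}\le G^+=\exp(L^{3/2})$.

*Property (i).* The function $y^+$ is increasing. By (6.6), $\tau^2V^+\ge c^2\xi_0^{-4}$ on $[\xi_0,2\xi_0]$, so $y^+$ grows there by a factor at least $\cosh(c/\xi_0)$. Hence $y^+\le1/\cosh(cL^{11})\le\exp(-L^{10})$ on $[0,t^\sharp]$.

*Condition (S2)* follows from (6.2) and (6.4).

*Condition (S3).* We have $\tau^+\exp(L^2)\asymp\tau$, and $\dot\alpha^+$ vanishes at $t_1^+$ and $T^+$. By (6.4), $y^+(t_1^+)\ge\frac12$. Since $q^+(\xi_1)=0$,
$$\dddot\alpha^+(t_1^+)=\tau^{-3}(q^+)''(\xi_1)\,\alpha^+(t_1^+)\ge e^{-CL}.$$
By (6.8), $P^+(t_1^+)\ge|\ell^+|y^+\ge e^{-CL}$.

*Condition (S4).* For $t\ge t^\sharp$, (6.8) gives $P^+>0$. For $t\le t^\sharp$, we have $|P^+|\le e^{CL}y^+\le\exp(-5L^2)$. ∎

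## 7. Proof of Theorem 1

### Preparing the datum

We first make a small $W^{1,p}$ change of the datum to arrange the following. At some point near $x^\circ$, taken as the origin, the flow with $X(0,a)=a$ satisfies, at $t=0$,
$$\gamma\ne0,\qquad\partial_{\mathbf e_0}b>0,\qquad\partial_t(\gamma\cdot F\mathbf e_0)=\dot\gamma\cdot\mathbf e_0+\gamma\cdot(\nabla u)\mathbf e_0<0.\tag{7.1}$$
Here $\mathbf e_0$ is the constant vector with $J\mathbf e_0=\gamma/|\gamma|$ at that point and time.

Add to $b$ a linear function cut off at radius $\epsilon$. Add to $u$ the perpendicular gradient of a quadratic form cut off at radius $\epsilon$. This prescribes $\nabla b$ and the trace-free matrix $\nabla u$ at a point. The change tends to zero in every $W^{1,p}$, $p<\infty$, as $\epsilon\to0$.

Under such changes the initial fields $\gamma$ and $\dot\gamma$ converge uniformly. For (Bq) this is trivial. Otherwise put $w_j=D_t^ju$. Then $\operatorname{div}w_1=\operatorname{tr}((\nabla u)^2)$, and $\operatorname{div}w_2$ is bilinear in $\nabla u,\nabla w_1$. For (TQG) only $w_1$ is needed, and
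$$(1-\Delta^{-1})\operatorname{curl}w_1=(u-\tfrac12\nabla^\perp h)\cdot\nabla b-u\cdot\nabla f-\Delta^{-1}\operatorname{curl}(u\cdot\nabla u).$$
For (IE),
$$\operatorname{curl}(bw_1)=0,\qquad\operatorname{curl}(bw_2)=-[bw_1,u],\qquad\int bw_j=0 .$$
The $L^p$ theory of these div–curl systems gives convergence of the $w_j$ in every $W^{1,p}$, hence uniformly.

First arrange that $\gamma$ does not vanish identically near $x^\circ$. For (TQG) it suffices that $\nabla u\ne\frac12\nabla\nabla^\perp h$ at $x^\circ$. For (IE) it suffices that $\operatorname{tr}((\nabla u)^2)\ne0$ there. Move the origin to a nearby point where $\gamma\neq0$.

Next prescribe $\nabla b(0)=\mathbf e_0$ and $\nabla u(0)=-\Gamma\,J\mathbf e_0\otimes\mathbf e_0$. Taking $\Gamma$ large and then $\epsilon$ small gives (7.1).

For (IE) we also pass to the Galilean frame in which $\int bu=0$. This does not affect (7.1), and we undo it at the end. Call the resulting datum $(b_*,u_*)$, and let $X_0$ be its flow on a short time interval.

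### The first stage

Fix $K$ as in Section 2, with also $K\ge\mathcal K(X_0)+1$ and $K\ge\sup|\nabla u|+1$. Enlarge the $c_j$ so that $\|X_0-a\|_{C^j}\le e^{c_j}$. For large $L_0$ put $\tau=e^{-L_0}$ and $T=2\tau$, so that $t_1=0$.

For $\mathbf e$ near $\mathbf e_0$, solve the first equation of (4.3) with $\alpha(0)=1$, $\dot\alpha(0)=0$. On $[0,T]$ we have $\gamma\cdot\ell=\gamma(0)\cdot\mathbf e+O(\tau)$. So $\dot\alpha(T)$ takes both signs as $\mathbf e$ turns through angles $\pm C\tau$. Choose $\mathbf e=\mathbf e_0+O(\tau)$ with $\dot\alpha(T)=0$.

By (4.3) and (7.1), both $\dddot\alpha(0)$ and $\min_{[0,T]}P$ are bounded below by a positive constant. The wave $y=\alpha|\ell|$ satisfies $|\dot y/y|\le K$. After normalising $y(T)=1$, we have a stage of level $L_0$.

### The limit

Take $L_0\ge L(5)$ and $L_{n+1}=L_n^2$. Choose $r_n\ge5$ tending to infinity with $L_n\ge L(r_n)$. Proposition 6 gives stages $X_n$ of level $L_n$.

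By (i), the intervals $[t_{1,n},T_n]$ are nested and shrink to a point $T_*\in(0,2e^{-L_0})$. Also $t_n^\sharp\uparrow T_*$ and $T_*-t_n^\sharp\asymp\tau_n$.

For $n\ge1$, property (i) gives $y_n\le\exp(-L_n^5)=k_n^{-L_n}$ on $[0,t^\sharp_{n-1}]$. By (ii), for $j\le\min(r_n,L_n)$,
$$|\nabla_{t,a}^j(X_{n+1}-X_n)|\le k_n^{-1/2}\quad\text{wherever }t\le t_{n-1}^\sharp\text{ or }|a|>\rho_n.\tag{7.2}$$
So $X_n$ converges, locally with all derivatives, on $([0,T_*]\times\mathbb T^2)\setminus\{(T_*,0)\}$. The limit $X$ is a solution on $[0,T_*)$ and gives a smooth Eulerian solution $(b,u)$. In particular, its initial datum is $C^\infty$.

**Proof of (c).** By (S1), the gradients of $X_n$, $X_n^{-1}$ and $\dot X_n$ are at most $k_n^{o(1)}$. By (ii), uniformly for $t\le T_*$, the increments of $X_n$, $X_n^{-1}$, $b_n$ and $u_n$ are then at most $k_n^{-1+o(1)}$ in $C^0$ and $k_n^{o(1)}$ in the spatial $C^1$ norm. By interpolation they are summable in each $C^{1-\epsilon}$.

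In particular $X(T_*)$ is a homeomorphism. Away from $(T_*,0)$, the map $X$ is smooth with Jacobian one. This proves (c) with $x_*=X(T_*,0)$. The point $x_*$ tends to the origin as $L_0\to\infty$.

**Proof of (b).** Take $x(t)=X(t,0)$, and evaluate at $t=t_n^\sharp$. Let all quantities on the right below belong to stage $n$. By (iii) and (7.2),
$$\nabla b=F^{-T}\nabla b_*-\lambda\alpha\,(\partial_{\mathbf e}b_*)\,J\ell+o(1),\qquad\nabla u=\dot FF^{-1}+\lambda\dot\alpha\,\ell\otimes J\ell+o(1).$$
The first term in each formula is $O(G^C)$. By (4.3) and (S3), $|\alpha\,\partial_{\mathbf e}b_*|=G^{O(1)}$ at $t_1$, and hence at $t^\sharp$. By (6.5), $|\dot\alpha(t^\sharp)|=\tau^2G^{O(1)}$. The term $\lambda\dot\alpha\,\ell\otimes J\ell$ contributes $-\lambda\dot\alpha|\ell|^2$ to the vorticity. Therefore
$$|\nabla b|=\tau^{-4}G^{O(1)},\qquad|\operatorname{curl}u|=\tau^{-2}G^{O(1)}.$$
Since $G=\tau^{o(1)}$ and $\tau\asymp T_*-t^\sharp$, this is (b).

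**Proof of (a).** Let $L_0\to\infty$, and use (ii) and (iii) for $n=0$ together with (7.2). The differences $X(0)-a$ and $\dot X(0)-u_*$ tend to zero uniformly. Their gradients tend to zero uniformly outside the disc $|a|\le\rho_0$, and are $O(e^{5L_0})$ inside it.

Now $(\nabla b)\circ X=F^{-T}\nabla b_*$ and $(\nabla u)\circ X=\dot FF^{-1}$, and $X(0)$ preserves area. Since $\rho_0^2e^{10pL_0}\to0$, we conclude that $(b,u)(0)\to(b_*,u_*)$ in $W^{1,p}$. Taking $L_0$ large completes the proof. ∎

## References

1. D. Crisan, D. D. Holm, E. Luesink, P. R. Mensah, W. Pan, *Theoretical and computational analysis of the thermal quasi-geostrophic model*, arXiv:2106.14850.
2. D. Crisan, P. R. Mensah, *Blow-up of strong solutions of the Thermal Quasi-Geostrophic equation*, arXiv:2201.06476.
3. D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}$ force*, arXiv:2605.29866.
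4. J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data*, I and II.
5. T. M. Elgindi, F. Pasqualotto, *From instability to singularity formation in incompressible fluids*, 2023.
6. L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, preprint, 2026.
7. Chen, Hou, Xiang, *On finite-time blow-up of the 2D inviscid Boussinesq equations*, preprint, 2026 (cited as described in [8]).
8. F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.
9. OpenAI, *Finite time blowup for the Euler equation*, manuscript, 2026. Exposition by F. Zheng, arXiv:2610.02509.
10. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.
11. D. Córdoba, L. Martínez-Zoroa, *Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\varepsilon}\cap L^2$ force*, arXiv:2309.08495; *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.
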